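\documentclass[11pt]{llncs}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\cdel}{c_{\mathrm{del}}}
\newcommand{\crel}{c_{\mathrm{rel}}}
\newcommand{\simi}{\mathrm{sim}}
\newcommand{\back}{\mathrm{back}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Tree Edit Distance in $O(nm^2)$ Time, with a Matching Lower Bound for Unlabeled Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
We give a combinatorial $O(nm^2)$-time algorithm for the edit distance between ordered trees of sizes $n\ge m$. This is below the $\Theta(nm^2(1+\log\frac nm))$ bound that is optimal for decomposition strategies~\cite{DMRW}. More generally, an $O(s^\tau)$-time min-plus product, $\tau>2$, yields time $O(nm^{\tau-1})$. The same holds for unrooted trees, where no subcubic algorithm was known for general costs. We then prove that the problem is hard even for \emph{unlabeled} trees with \emph{unit} costs. Under the Clique hypotheses it requires $n^{\omega-o(1)}$ time when $m=n$, and $(nm^2)^{1-o(1)}$ time for combinatorial algorithms whenever $n$ and $m$ are polynomially related. The best previous lower bound for unit costs was quadratic. Finally, for bounded integer costs, computing the distances between all pairs of subtrees has the same exponent as the bounded-difference min-plus product.
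\end{abstract}

\section{Introduction}

Ordered trees describe RNA secondary structures, XML documents, parse trees and planar shapes. The usual way to compare two of them is the \emph{tree edit distance} of Tai~\cite{Tai}. Given rooted ordered trees $F$ and $G$ with labeled nodes, we may relabel a node, delete a node (its children take its place), or insert a node, with at most one operation per node. Deleting or inserting $u$ costs $\cdel(u)$, and changing the label of $u$ to that of $v$ costs $\crel(u,v)$. These costs depend only on the labels. The distance $\delta(F,G)$ is the least cost of turning $F$ into $G$. We speak of \emph{unit costs} when every change costs~$1$, and of \emph{unlabeled} trees when there is only one label.

\paragraph{Previous results.}
Let $n=|F|\ge m=|G|$, and let $\omega$ be the exponent of matrix multiplication. After the algorithms of Tai~\cite{Tai}, Zhang and Shasha~\cite{ZS} and Klein~\cite{Klein}, Demaine, Mozes, Rossman and Weimann~\cite{DMRW} reached $O(nm^2(1+\log\frac nm))$ time and $O(nm)$ space. They also proved that no \emph{decomposition strategy} algorithm is faster. Dudek and Gawrychowski~\cite{DG} obtained the same bounds for unrooted trees.

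Mao~\cite{Mao} broke the cubic barrier for unit costs, and Pi\'oro~\cite{Pioro} extended this to unrooted trees, in $O(n^{2.9417})$ time. Nogler et al.~\cite{NPSVXY} solved the rooted problem with general costs in time $\tilde O((n/m)^{1+o(1)}(T(m)+m^{2+o(1)}))$, where $T(m)$ is the time of an $m\times m$ min-plus product. For unit costs they obtained $n^{1+o(1)}m^{(1+\omega)/2}$. Alman and Vassilevska Williams~\cite{AVW} recently showed that min-plus products, and hence rooted tree edit distance with polynomially bounded integer costs, take truly subcubic time.

As for general lower bounds, Bringmann, Gawrychowski, Mozes and Weimann~\cite{BGMW} reduced all-pairs shortest paths and maximum-weight clique to tree edit distance. Their reductions rely on large costs. For unit costs only the quadratic bound inherited from strings~\cite{BI} was known. Hu, Nogler and Saha~\cite{HNS} proved a lower bound for the dynamic problem, and described it as a major open question whether the static unit-cost problem is harder than string edit distance; see also~\cite{HKNS}.

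\paragraph{Our results.}
We improve both the algorithm and the lower bound of~\cite{DMRW}.

Our algorithm runs in $O(nm^{\tau-1})$ time whenever $s\times s$ min-plus products take $O(s^\tau)$ time, with $\tau>2$ (Theorem~\ref{thm:alg}). With the schoolbook product this is $O(nm^2)$. For rooted trees the gain over~\cite{NPSVXY} is the removal of the polylogarithmic and $(n/m)^{o(1)}$ factors, and a short proof. For unrooted trees the exponent drops: below $3$ for general costs, and from $2.9417$ to $(3+\omega)/2<2.686$ for unit costs.

Our main result is the lower bound (Theorem~\ref{thm:clique}). The \emph{Clique hypothesis} states that there are no $\kappa\ge3$ and $\varepsilon>0$ for which a $\kappa$-clique in a $\nu$-vertex graph can be detected in $O(\nu^{\omega\kappa/3-\varepsilon})$ time. The \emph{combinatorial Clique hypothesis} excludes $O(\nu^{\kappa-\varepsilon})$ time for algorithms that do not use fast matrix multiplication; see~\cite{ABV}. Under the first, the distance between two unlabeled $n$-node trees requires $n^{\omega-o(1)}$ time. Under the second, combinatorial algorithms require $(nm^2)^{1-o(1)}$ time for $n=m^\gamma$ and every fixed $\gamma\ge1$, which matches our algorithm. This answers the question of~\cite{HNS} for combinatorial algorithms, and for all algorithms if $\omega>2$. Since the trees are unlabeled, the bounds hold for every alphabet and every cost function with a positive deletion cost and free identity relabelings.

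For unrestricted algorithms we do not close the gap between the exponents $\omega$ and $(3+\omega)/2$. We do identify the obstacle. With bounded integer costs, computing the distances between all pairs of subtrees has exactly the exponent of the bounded-difference min-plus product (Theorem~\ref{thm:bd}).

\paragraph{Roadmap.}
Section~\ref{sec:pre} recasts the problem as a longest-walk problem. Section~\ref{sec:alg} gives the algorithm and Section~\ref{sec:lb} the lower bounds. Section~\ref{sec:conc} lists what remains open.

\section{Background and Framework}\label{sec:pre}

We write $F_u$ for the subtree rooted at $u$, and $F_u-u$ for the forest of proper descendants of $u$. Two nodes are \emph{comparable} if they are equal or one is an ancestor of the other. A forest with $n$ nodes is a balanced word of $2n$ parentheses, in which $u$ opens at position $\ell(u)$ and closes at position $r(u)$. Evaluating, adding and comparing costs takes constant time.

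The \emph{all-pairs problem} asks for $\delta(F_u-u,G_v-v)$ for all $u\in F$ and $v\in G$. Every decomposition strategy algorithm solves it along the way~\cite{DMRW}, and so will ours.

\subsection{Mappings}

A \emph{mapping} is a set of pairs $(u,v)\in F\times G$ for which the assignments $\ell(u)\mapsto\ell(v)$ and $r(u)\mapsto r(v)$ define a strictly increasing function. Equivalently, it is one-to-one and preserves ancestry and left-to-right order. The \emph{gain} of a pair is $\eta(u,v)=\cdel(u)+\cdel(v)-\crel(u,v)$, and $\simi(F,G)$ is the largest total gain of a mapping. By~\cite{Tai},
\[
\delta(F,G)=\sum_{u\in F}\cdel(u)+\sum_{v\in G}\cdel(v)-\simi(F,G).
\]
For unlabeled trees with deletion cost $c$ this equals $c\,(|F|+|G|-2\mu(F,G))$, where $\mu(F,G)$ is the largest number of pairs in a mapping.

\subsection{Max-Plus Products}

Since we maximize, we use the product $(X\star Y)[i,j]=\max_k(X[i,k]+Y[k,j])$, which is the min-plus product up to signs. An integer matrix is \emph{$W$-bounded-difference} if horizontally or vertically adjacent entries differ by at most $W$~\cite{BGSV}.

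Two known bounds on $s\times s$ products give our numerical corollaries. For constant $W$, bounded-difference products take $s^{(3+\omega)/2+o(1)}$ time~\cite{CDXZ}, even deterministically~\cite{JPSX}. For arbitrary real entries, a recent preprint~\cite{EZ} following~\cite{AVW} gives $O(s^{2.993})$ time. Our theorems do not depend on either bound.

\subsection{The Alignment Graph}

Alignment graphs for trees are central to~\cite{NPSVXY}. Our version has backward edges, a device used for strings in~\cite{GK}.

Let $L=\max(0,\max_{u,v}\eta(u,v))$. A \emph{point} is an integer pair $p=(p_1,p_2)\in[0,2n]\times[0,2m]$. Let $\simi(p,q)$ be the largest gain of a mapping that uses only positions in $(p_1,q_1]$ in $F$ and in $(p_2,q_2]$ in $G$. It is $0$ if one of these intervals is empty. The graph $\Gamma$ on the points has two kinds of edges.
\begin{itemize}
\item \emph{Grid edges} increase one coordinate by $1$, with weight $0$, or decrease one coordinate by $1$, with weight $-L$.
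\item For each pair $(u,v)$, a \emph{jump} leads from $(\ell(u)-1,\ell(v)-1)$ to $(r(u),r(v))$. Its weight is $\eta(u,v)+\simi\big((\ell(u),\ell(v)),(r(u)-1,r(v)-1)\big)$, that is, $\eta(u,v)+\simi(F_u-u,G_v-v)$.
\end{itemize}
The \emph{distance} from $p$ to $q$ is the \emph{largest} weight of a walk from $p$ to $q$. Put $\back(p,q)=\max(p_1-q_1,0)+\max(p_2-q_2,0)$. With grid edges alone, the distance is $-L\cdot\back(p,q)$.

\begin{lemma}\label{lem:graph}
The graph $\Gamma$ has no closed walk of positive weight. If $p\le q$ coordinatewise, then the distance from $p$ to $q$ is $\simi(p,q)$. This remains true in any subgraph that keeps the grid edges and the jumps of the pairs lying within $(p_1,q_1]$ and $(p_2,q_2]$.
\end{lemma}

\begin{proof}
Fix $p$ and let $\varphi(q)=\simi(p,q)-L\cdot\back(p,q)$, so that $\varphi(p)=0$. We claim that $\varphi(q')\ge\varphi(q)+w$ for every edge $q\to q'$ of weight $w$.

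For forward grid edges this is monotonicity. Consider a backward edge, say in the first coordinate. If $q_1>p_1$, then $\back$ is unchanged, and we lose at most the one pair that uses position $q_1$. If $q_1\le p_1$, then $\simi$ stays $0$ and $\back$ grows by $1$.

For a jump, take a mapping of gain $w$ within $(q_1,q_1']$ and $(q_2,q_2']$. Discard its pairs that use a position $\le p_1$ in $F$ or $\le p_2$ in $G$. There are $\back(p,q)-\back(p,q')$ such positions in the two intervals, and each accounts for at most one pair, of gain at most $L$. Appending the remaining pairs to an optimal mapping for $\simi(p,q)$ proves the claim.

So every walk from $p$ to $q$ weighs at most $\varphi(q)$. This gives the first assertion and the upper bound in the second. Conversely, the outermost pairs of an optimal mapping occur from left to right on both sides. Their jumps, joined by forward grid edges, form a walk of weight at least $\simi(p,q)$. \qed
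\end{proof}

\section{The Algorithm}\label{sec:alg}

The weight of a jump is itself a distance, so $\Gamma$ is not known in advance. We start with the grid and insert the jumps from the inside out. A recursive partition of the pairs $(u,v)$ lets us do this while keeping distances only between a few boundary points.

\paragraph{Clusters.}
A \emph{cluster} of a forest consists of one or two disjoint intervals of positions that together contain both positions of each node, or neither. We identify it with its set of nodes. Its \emph{width} is the length of its longer interval. A cluster of width $1$ is a single node. Decompositions into such pieces are a familiar tool; see~\cite{HKNS} and the references there.

\begin{lemma}\label{lem:clusters}
For a forest with $n$ nodes, we can build in $O(n)$ time a hierarchy of clusters, whose root is $(0,2n]$ and whose leaves have width $1$, with the following properties.
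\begin{enumerate}[(a)]
\item Each cluster of width $w\ge2$ is partitioned into at most three children, whose intervals are subintervals of its own. The widths of its grandchildren are at most $\lceil w/2\rceil$.
\item The children are ordered so that no node of an earlier child is an ancestor of a node of a later child.
\item For every integer $s\ge1$, there are $O(n/s)$ clusters of width greater than $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Halve the longer interval. This gives intervals $I_1,I_2,I_3$ from left to right, where $I_3$ may be empty, and their concatenation is a balanced word. The \emph{height} of a cut in this word is the number of parentheses open at it. Let $h$ be the least height of a cut of $I_2$, its two ends included. Cut $I_2$ at height $h$, cut $I_1$ at its last cut of height $h$, and cut $I_3$ at its first cut of height $h$. These cuts exist because heights change by $\pm1$ and are $0$ at both ends of the word.

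Between the first and third cuts the height is at least $h$. Hence the two factors delimited by the cuts are balanced. They are the first two children, and the rest of the word is the third; empty children are omitted. The first two are closed under taking descendants within the cluster, which gives (b). Each child meets at most two of the $I_j$, each in an interval. So at most one of its intervals is longer than $\lceil w/2\rceil$, and that one is halved next. This gives (a).

By (a), each position lies in at most two clusters of width in $(s,2s]$, so there are at most $4n/s$ of them. Summing over $s,2s,4s,\dots$ gives (c).

Within each interval, heights differ from depths in the forest by a constant. After linear preprocessing, range minima of depths take constant time~\cite{BFC}, so binary search finds the cuts in $O(\log w)$ time. By (c) the total is $O(n)$. \qed
\end{proof}

\paragraph{Regions.}
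The \emph{span} of a cluster is the union of the ranges $[a,b]$ over its intervals $(a,b]$, and the numbers $a,b$ are its \emph{ends}. For clusters $A$ of $F$ and $B$ of $G$, the \emph{region} $(A,B)$ is the product of their spans. Its \emph{jumps} are those of the pairs in $A\times B$; they start and end in the region. A point $(x,y)$ of the region is on the \emph{boundary} if $x$ is an end of $A$, or if $y$ is an end of $B$ and $B$ is not the root of its hierarchy. The other points are \emph{interior}. Replacing one of $A,B$ by its children gives the \emph{child regions}. We use two facts.
\begin{itemize}
\item[($\ast$)] Every edge incident to an interior point $(x,y)$ is a grid edge within the region or a jump of the region. Indeed, positions $x$ and $x+1$ belong to $A$, and positions $y$ and $y+1$, where they exist, belong to $B$.
\item[($\ast\ast$)] An interior point of a child region is on the boundary of neither the parent region nor another child region. Indeed, a coordinate strictly inside an interval of a child cluster is not an end of the parent cluster, and is not in the span of another child.
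\end{itemize}

\paragraph{The Algorithm.}
The \emph{current graph} consists of the grid edges and the jumps inserted so far; it is never stored. The procedure $\Solve(A,B,D)$ receives the table $D$ of current distances between the boundary points of the region $(A,B)$. It inserts all jumps of the region and returns the updated table. Maxima of tables are taken entrywise.

\begin{enumerate}[(1)]
\item If both widths are $1$, then $A=\{u\}$, $B=\{v\}$, and all points of the region are on the boundary. Read $\simi(F_u-u,G_v-v)$ from $D$ and add $\eta(u,v)$ to get the weight $w$ of the jump $p\to q$ of $(u,v)$. Return $\max(D,\;D[\cdot,p]+w+D[q,\cdot])$.
\item Otherwise, form the child regions by splitting a cluster of larger width. Let $\partial$ be the boundary of $(A,B)$, and let $S$ be the union of $\partial$ and the boundaries of the child regions. Let $E$ be the table of grid distances on $S$. Set
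\[
D_S=\max\big(E,\;E[S,\partial]\star D\star E[\partial,S]\big).
\]
\item For each child region in the order of Lemma~\ref{lem:clusters}, with boundary $\partial'$, call $\Solve$ on it with the table $D_S[\partial',\partial']$. With $D'$ the result, set
\[
D_S\leftarrow\max\big(D_S,\;D_S[S,\partial']\star D'\star D_S[\partial',S]\big).
\]
\item Return $D_S[\partial,\partial]$.
\end{enumerate}
We call $\Solve$ on the two root clusters with the table of grid distances. The entry for $(0,0)$ and $(2n,2m)$ in the result is $\simi(F,G)$. Step (1) solves the all-pairs problem.

\begin{lemma}\label{lem:correct}
Every jump receives its weight in $\Gamma$, and the tables computed in steps (1)--(4) hold the distances in the current graph.
\end{lemma}

\begin{proof}
We use induction along the execution. The current graph is a subgraph of $\Gamma$, so distances are well defined.

In step (1), let $u'$ and $v'$ be proper descendants of $u$ and $v$. In the call that separates $(u',v')$ from $(u,v)$, Lemma~\ref{lem:clusters}(b) puts $(u',v')$ in an earlier child. Its jump is therefore present, and by Lemma~\ref{lem:graph} the value read from $D$ is correct. As there is no positive closed walk, some longest walk uses the new jump at most once. So the update is correct.

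In steps (2) and (3), every finite value on the right-hand side is the weight of a current walk. It remains to show that no walk is missed.

In step (2), a walk between points of $S$ either avoids $\partial$, or can be cut at its first and last visits to $\partial$. By ($\ast$), the whole walk in the first case, and its two outer parts in the second, use only edges incident to interior points. No jump of the region is present yet, so these are grid edges and are accounted for by $E$. The middle part is accounted for by $D$.

In step (3), the endpoints of a walk between points of $S$ are not interior to the child region, by ($\ast\ast$). By ($\ast$), the walk stays outside the child region before its first and after its last visit to $\partial'$, and stays outside entirely if there is no visit. These parts use no new jump, so the old $D_S$ accounts for them. The middle part is accounted for by $D'$. \qed
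\end{proof}

\paragraph{Time Complexity.}
Suppose that $s\times s$ products take $O(s^\tau)$ time, with $\tau>2$. Consider a call in which the larger width is $w$. If $w>2m$, then the root cluster of $G$ has not been split, and $S$ consists of $O(1)$ vertical lines of $2m+1$ points. Otherwise $S$ consists of $O(1)$ axis-parallel segments of $O(w)$ points. The call performs at most eight products, so it takes $O(\min(w,m)^\tau)$ time outside its recursive calls.

By Lemma~\ref{lem:clusters}(c), there are $O(n/m)$ calls with $w>2m$. There are $nm$ calls with $w=1$. Now let $s\le2m$ be a power of two, and consider a call with $s<w\le2s$. We always split the wider cluster, so each of $A$ and $B$ is a root or has a parent of width greater than $s$. This leaves $O(n/s)$ choices for $A$ and $O(m/s)$ for $B$, and no pair of clusters occurs twice. The total time is
\[
O\Big(\frac nm\,m^\tau+\sum_{s}\frac{nm}{s^2}\,s^\tau\Big)=O(nm^{\tau-1}).
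\]
The recursion stack holds $O(1+\log\frac nm)$ calls with $w>2m$, and $O(1)$ calls for each $s$. With schoolbook products, the working space is thus $O(n+m^2(1+\log\frac nm))$.

Because of the backward edges, moving either endpoint by one grid step changes a distance by at most $L$. Products of tables inherit this property. If the costs are integers in $[0,W]$, then $L\le2W$. Cutting the tables along the segments then turns each product into $O(1)$ products of $2W$-bounded-difference matrices, which we make square by repeating last rows and columns.

\paragraph{Unrooted Trees.}
In the unrooted problem~\cite{Klein,DG}, the labels are on the edges, $n$ and $m$ count edges, and each vertex has a cyclic order of edges. Starting the Euler tour anywhere gives a balanced word, that is, a forest whose nodes are the edges. The distance is the minimum over both starting points. A mapping preserves the cyclic order of the two tours, so the starting point in $F$ may be fixed arbitrarily.

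Fix a tour of $G$ too, and write it twice, on positions $1,\dots,4m$. Each $v\in G$ gives two \emph{down arcs}, $(\ell(v),r(v))$ and $(\ell(v)+2m,r(v)+2m)$, and one \emph{up arc}, $(r(v),\ell(v)+2m)$. For $0\le y<2m$, the interval $(y,y+2m]$ contains exactly one arc of each $v$, and these arcs form the forest of the tour started at $y$. Define mappings and $\Gamma$ as before, with arcs in place of the nodes of $G$. Lemma~\ref{lem:graph} holds with the same proof. The answer is given by the largest distance from $(0,y)$ to $(2n,y+2m)$, and these are boundary points of the root region.

Give each cluster of $G$ both copies of its intervals, and give each region the jumps of all three arcs of its nodes. Facts ($\ast$) and ($\ast\ast$) still hold. We run $\Solve$ twice.

The first pass inserts the jumps of down arcs, two in each execution of step (1). A down arc of $v$ encloses only down arcs of proper descendants of $v$, so Lemma~\ref{lem:correct} applies. Every call saves its final table $D_S$.

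The second pass starts from the output of the first and inserts the jumps of up arcs. The up arc of $v$ encloses only down arcs and up arcs of proper ancestors of $v$. So we visit the children of clusters of $G$ in reverse order, and step (1) is again correct. In step (2) we let $E$ be the table saved by the same call in the first pass. It holds the distances in a subgraph of the current graph that contains all current edges incident to interior points. This is all that the proof of Lemma~\ref{lem:correct} requires of $E$. The time analysis is unchanged, and we have proved the following.

\begin{theorem}\label{thm:alg}
Let $\tau>2$, and suppose that $s\times s$ max-plus products take $O(s^\tau)$ time. Then the edit distance between rooted or unrooted trees of sizes $n\ge m$, and the all-pairs problem for rooted trees, take $O(nm^{\tau-1})$ time. For integer costs in $[0,W]$, the assumption is needed only for $2W$-bounded-difference matrices.
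\end{theorem}

In particular, the time is $O(nm^2)$ by a combinatorial algorithm, $O(nm^{1.993})$ using~\cite{EZ}, and $nm^{(1+\omega)/2+o(1)}$ for bounded integer costs.

\section{Tight Lower Bounds}\label{sec:lb}

Both of our reductions use trees with three arms. We first give the simpler one, which uses labels and bounded costs. We then replace the labels by shapes.

The idea is that an optimal mapping stops following each arm at some depth, in $F$ and in $G$. The rest of each arm of $F$ is matched with the rest of the \emph{next} arm of $G$. This ties the six depths together in pairs. The three remaining indices play the role of the vertices of a triangle, and no large costs are needed to keep them consistent.

\paragraph{Tripods.}
An \emph{arm} is a sequence of \emph{items}. An item is a \emph{spine node}, an \emph{out-pendant} or an \emph{in-pendant}, where a pendant is a tree. The first item is a spine node. Take three arms, indexed by $t$ modulo $3$. Let $O_t$ list the spine nodes and out-pendants of arm $t$ in order, and let $I_t$ list its spine nodes and in-pendants in reverse order. The \emph{tripod} with these arms is the tree with parenthesis word
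\[
O_0\,I_1\;\;O_1\,I_2\;\;O_2\,I_0 .
\]
Here a pendant stands for its own word, and each spine node opens at its first occurrence and closes at its second. Thus arm $0$ runs down from the root, and arms $1$ and $2$ run up from two leaves to meet it. We call $O_tI_{t+1}$ \emph{sector} $t$. Its pendants, from left to right, are the out-pendants of arm $t$ followed by the in-pendants of arm $t+1$ in reverse order.

In both reductions $F$ and $G$ are tripods, and $F$ has no in-pendants. A mapping is \emph{regular} if, for each $t$, it matches spine nodes of arm $t$ only with spine nodes of arm $t$, and pendant nodes of sector $t$ only with pendant nodes of sector $t$. We need two observations.
\begin{itemize}
\item[(T1)] Suppose that spine nodes $e\in F$ and $e'\in G$ of arm $t$ are matched. Then nodes of the items preceding $e$ in arm $t$ are matched only with nodes of the items preceding $e'$ in arm $t$, and conversely. This is because they are the proper descendants of the spine node if $t\ne0$, and the nodes outside its subtree if $t=0$.
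\item[(T2)] Cut each of the six arms into a \emph{front} and a \emph{back}. For each $t$, match items of the two fronts of arm $t$ in order, spine nodes with spine nodes and out-pendants with out-pendants. Match pendants in the back of arm $t$ of $F$ with in-pendants in the back of arm $t+1$ of $G$, from left to right. Use any mapping within each pair of pendants. The result is a mapping, because it is increasing on each sector.
\end{itemize}

\paragraph{Bounded Costs.}
We store a matrix in the similarities of prefixes of two paths. The telescoping of gains comes from~\cite{BGMW}.

\begin{lemma}\label{lem:prefix}
Let $Z$ be a $W$-bounded-difference matrix indexed by $0,\dots,N$, with $Z[0,0]=0$. There are integer gains in $[0,8W]$ on $\{1,\dots,2N\}^2$ such that, for all $0\le x,y\le N$, the best increasing matching between $\{1,\dots,N+x\}$ and $\{1,\dots,N+y\}$ has gain $Z[x,y]+W(x+y)$.
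\end{lemma}

\begin{proof}
For $0\le a,b\le2N$, put $a'=\max(a-N,0)$, $b'=\max(b-N,0)$ and
\[
\Phi(a,b)=\min\big\{4Wa,\;4Wb,\;Z[a',b']+W(a'+b')\big\}.
\]
The third term is nondecreasing in $a$ and $b$ and lies in $[0,4WN]$. So $\Phi$ vanishes if $ab=0$, equals the third term if $a,b\ge N$, and grows by between $0$ and $4W$ per step. Give $(a,b)$ the gain $\Phi(a,b)-\Phi(a-1,b-1)$. By induction on the usual recurrence for prefixes, the best matching for lengths $a,b$ has gain $\max\{\Phi(a-1,b),\Phi(a,b-1),\Phi(a,b)\}=\Phi(a,b)$. \qed
\end{proof}

\begin{theorem}\label{thm:bd}
Any $k$ products of $W$-bounded-difference $(N+1)\times(N+1)$ matrices reduce in $O(kN^2)$ time to one all-pairs instance with trees of sizes $9kN+1$ and $9N$ and integer costs in $[0,16W]$. Consequently, for every $\tau>2$ the following are equivalent:
\begin{enumerate}[(i)]
\item for every constant $W$, $W$-bounded-difference products take $O(s^\tau)$ time;
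\item for every constant $W$, the all-pairs problem with integer costs in $[0,W]$ takes $O(n^\tau)$ time.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider one product $X\star Y$, shifted so that $X[0,0]=Y[0,0]=0$. Each arm of $F$ and $G$ has spine nodes $1,\dots,2N$, with a one-node pendant just before each of $N+1,\dots,2N$. These are out-pendants in $F$ and in-pendants in $G$.

Two pendants of the same sector have gain $2W$. The spine nodes of arms $1$ and $2$ have the gains of Lemma~\ref{lem:prefix} for the transposes of $X$ and $Y$, respectively. All other gains are $0$. To realize these gains, use distinct labels, $\cdel=8W$ and $\crel(u,v)=16W-\eta(u,v)$. Let $u$ and $v$ be spine nodes $N+i$ and $N+j$ of arm $0$ in $F$ and $G$. We claim that
\begin{equation}\label{eq:prod}
\simi(F_u-u,G_v-v)=6WN-W(i+j)+(X\star Y)[i,j].
\end{equation}

Take a mapping between these forests and drop its pairs of gain $0$. It becomes regular. Let $N-x_t$ be the number of pendant pairs in sector $t$. Only $N-i$ and $N-j$ pendants of arm $0$ remain in the two forests, so $x_0\ge i$ and $x_2\ge j$.

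The pendants of arm $t$ lie in different sectors in $F$ and in $G$. By (T1), a pendant that precedes a matched spine node is therefore unmatched. Hence the matched spine nodes of arm $t$ have index at most $N+x_t$ in $F$ and at most $N+x_{t-1}$ in $G$. The gain is thus at most
\begin{align*}
&X[x_0,x_1]+W(x_0+x_1)+Y[x_1,x_2]+W(x_1+x_2)+2W\textstyle\sum_t(N-x_t)\\
&\qquad=6WN+\big(X[x_0,x_1]-Wx_0\big)+\big(Y[x_1,x_2]-Wx_2\big).
\end{align*}
This is nonincreasing in $x_0$ and $x_2$, so it is at most the right-hand side of~\eqref{eq:prod}. Conversely, for $x_0=i$, $x_2=j$ and any $x_1$, the displayed value is attained by (T2), with the fronts of arm $t$ ending at spine nodes $N+x_t$ in $F$ and $N+x_{t-1}$ in $G$.

For $k$ products, put $k$ copies of $F$ with disjoint labels under a new root, and give each copy its own gains against $G$. This proves the reduction, and hence that (ii) implies (i). The converse is Theorem~\ref{thm:alg}. \qed
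\end{proof}

\paragraph{Unlabeled Trees.}
Unlabeled trees cannot store an arbitrary matrix in this way. We encode matrices of inner products instead. Given vectors $p_{t,i},q_{t,i}\in\{0,1\}^d$ for $t$ modulo $3$ and $1\le i\le N$, our goal is to compute
\[
\Psi=\max_{1\le x_0,x_1,x_2\le N}\;\sum_t\ip{p_{t,x_t}}{q_{t,x_{t-1}}}.
\]

We first build strings whose prefixes compare only their last vectors. A \emph{symbol} is a vector in $\{0,1\}^K$, where $K=8d$. The coordinates form four groups, of sizes $d,d,d$ and $5d$. The input vectors occupy the first group. Let $a$, $b'$ and $c$ be the indicator vectors of the second, third and fourth groups, and let $b=b'+c$. The strings $P_t$ and $Q_t$ consist of the following blocks, in increasing order of index:
\[
\begin{array}{lll}
P_t:\quad & (b,a,0)\ \text{ for } -N<i\le0,\qquad & (b,a,p_{t,i})\ \text{ for } 1\le i\le N;\\[2pt]
Q_t: & (a,0,0,0)\ \text{ for } -2N<j\le0,\qquad & (a,0,b',q_{t,j})\ \text{ for } 1\le j\le N.
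\end{array}
\]
Let $P_t^f$ and $Q_t^g$ be the prefixes that end with blocks $f$ and $g$. The \emph{weight} of a pair of symbols is their inner product. Between $P_t$ and $Q_t$, the pairs $(a,a)$ and $(b,b')$ have weight $d$, the pairs $(p_{t,i},q_{t,j})$ have weight at most $d$, and all others have weight $0$.

\begin{lemma}\label{lem:select}
For $1\le f,g\le N$, the largest weight of an increasing matching between $P_t^f$ and $Q_t^g$ is $d(N+f+g-1)+\ip{p_{t,f}}{q_{t,g}}$. It is attained by a matching that uses every symbol of $P_t^f$.
\end{lemma}

\begin{proof}
For block $i\le f$ of $P_t$, let $j=i-f+g$. Match its $b$ with the third symbol of block $j-1$ of $Q_t$, and its $a$ with the $a$ of block $j$. Match its last symbol with the second symbol of block $j$ if $i<f$, and with $q_{t,g}$ if $i=f$. This is increasing. It has $N+f$ pairs $(a,a)$, $g-1$ pairs $(b,b')$, and the pair $(p_{t,f},q_{t,g})$, as required.

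For the upper bound, drop the pairs of weight $0$. Put a credit of $d$ on each of the $N+f$ copies of $a$ in $P_t^f$ and each of the $g$ copies of $b'$ in $Q_t^g$. These pay for the pairs $(a,a)$ and $(b,b')$. Cut both strings just after every pair of input vectors. This divides the instance into pieces made of whole blocks, with no pair joining different pieces.

Every nonempty piece has an unspent credit. This is clear if one of its two sides is empty. Otherwise, the last $a$ on its $P$-side follows all copies of $b$ there, and the last $b'$ on its $Q$-side follows all copies of $a$ there. If both were matched, their pairs would cross.

The unspent credit of a piece pays for the pair of input vectors that ends it. If the final piece, which follows all the cuts, is nonempty, then one credit is left over and the weight is at most $d(N+f+g-1)$. If it is empty, then the last pair is $(p_{t,f},q_{t,g})$, and we count its actual weight in place of the credit. \qed
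\end{proof}

Next we turn a symbol $z$ into an unlabeled tree $T(z)$. It has a \emph{handle}, which is a path of $(K+1)^2$ nodes starting at the root. From the lowest node of the handle hang $K$ paths, the $i$th of which has $K+z_i$ nodes. Put $\beta=(K+1)^2+K^2$.

\begin{lemma}\label{lem:shape}
Deleting the roots of two unlabeled trees decreases $\mu$ by exactly $1$. Moreover, $\mu(T(z),T(z'))=\beta+\ip z{z'}$ for all symbols $z,z'$.
\end{lemma}

\begin{proof}
If both roots are matched, they are matched with each other. So at most one pair involves a root. Conversely, the pair of roots can be added to any mapping that avoids them. This proves the first claim, and lets us strip the handles.

A mapping between the remaining forests induces an increasing partial matching of their paths. If it uses all $K$ paths, its size is at most $\sum_i(K+\min(z_i,z'_i))=K^2+\ip z{z'}$, and this is attainable. Otherwise its size is at most $(K-1)(K+1)<K^2$. \qed
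\end{proof}

\begin{lemma}\label{lem:tripod}
In $O(Nd^2)$ time we can construct unlabeled trees $F$ and $G$ with $O(Nd^2)$ nodes such that $\mu(F,G)=C+\Psi$. The number $C$ depends only on $N$ and $d$, and $G$ does not depend on the vectors $p_{t,i}$.
\end{lemma}

\begin{proof}
Arm $t$ of $F$ starts with $H$ spine nodes, called \emph{anchors}. Then, for each symbol $z$ of $P_t$, it has the out-pendant $T(z)$ followed by $d$ spine nodes. Arm $t$ of $G$ is built from $Q_t$ in the same way, except that each block $j$ with $2\le j\le N$ begins with three extra in-pendants $T(0),T(0),T(c)$. We choose $H=O(Nd^2)$, depending only on $N$ and $d$, larger than the total number of non-anchors in the two trees. Let
\[
C=3\big(H+6N\beta+(9N-1)d\big).
\]

\smallskip\noindent\emph{A mapping of size $C+\Psi$.}
Fix $x_0,x_1,x_2$. For each $t$, write $f=x_t$ and $g=x_{t-1}$, and let the fronts of arm $t$ end with block $f$ in $F$ and block $g$ in $G$. Match the anchors. Follow the matching of Lemma~\ref{lem:select}, matching the pendant and the $d$ spine nodes of each symbol with those of its partner.

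The back of arm $t$ of $F$ has $N-f$ triples of pendants $T(b),T(a),T(p_{t,i})$. The back of arm $t+1$ of $G$ has $N-f$ triples of in-pendants, which read $T(c),T(0),T(0)$ from left to right. Match these in order. By (T2) we obtain a mapping. Arm $t$ of $F$ has $6N$ pendants and $\ip bc=5d$, so by Lemma~\ref{lem:shape} the number of its matched nodes is
\begin{equation}\label{eq:arm}
H+6N\beta+5d(N-f)+3d(N+f)+d(N+f+g-1)+\ip{p_{t,f}}{q_{t,g}}.
\end{equation}
This equals $C/3+d(g-f)+\ip{p_{t,f}}{q_{t,g}}$. The terms $d(g-f)$ cancel when we sum over $t$, so $\mu(F,G)\ge C+\Psi$.

It remains to show that, in a largest mapping $M$, each arm of $F$ obeys the bound~\eqref{eq:arm} for one common choice of $x_0,x_1,x_2$.

\smallskip\noindent\emph{The mapping $M$ is regular.}
It has at least $3H$ pairs, and fewer than $H$ of them involve a non-anchor. So arms $1$ and $2$ of $F$ contain anchors $u_1$ and $u_2$ that are matched with anchors. Their partners are incomparable and in the same order, so they lie in arms $1$ and $2$ of $G$. A node is a spine node of arm $0$, $1$ or $2$ according as it is comparable with both of $u_1,u_2$, with $u_1$ only, or with $u_2$ only. Otherwise it is a pendant node of sector $0$, $1$ or $2$ according as it lies to the left of, between, or to the right of them. The same holds in $G$, and $M$ preserves these relations.

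\smallskip\noindent\emph{Pendants.}
Call a pendant $T(z)$ of $F$ and a pendant $T(z')$ of $G$ \emph{paired} if $M$ matches a node of one handle with a node of the other. A handle node is comparable with all nodes of its own pendant and with no other pendant node. So paired pendants are matched only with each other, and pairing preserves left-to-right order. By Lemma~\ref{lem:shape}, $T(z)$ then has at most $\beta+\ip z{z'}$ matched nodes. We call $\ip z{z'}$ its \emph{surplus}.

In an unpaired pendant of $F$, the matched handle nodes all go to one hanging path, so there are at most $K+1$ of them. Such a pendant has at most $(K+1)+K(K+1)\le\beta$ matched nodes, and we give it surplus $0$.

\smallskip\noindent\emph{The three indices.}
Let $N-x_t$ be the number of copies of $T(b)$ in sector $t$ that are paired with copies of $T(c)$. There are $N-1$ copies of $T(c)$ in the sector, so $1\le x_t\le N$. These are the only pairs with an in-pendant that have positive surplus. We make two claims.
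\begin{enumerate}[(a)]
\item In arm $t+1$ of $G$, no block after $x_t$ has a matched spine node.

Suppose that block $j\ge2$ has one. The $j-1$ copies of $T(c)$ that precede it lie in sector $t$, while arm $t+1$ of $F$ has no pendant in that sector. By (T1) and regularity they are unmatched. So $N-x_t\le N-j$.
\item In arm $t$ of $F$, no block after $x_t$ has a matched spine node or a pendant paired with an out-pendant.

We may assume $x_t<N$. The first $T(b)$ that is paired with a $T(c)$ begins a block of index at most $x_t+1$. Its partner lies in arm $t+1$ of $G$. So by (T1) no later spine node of arm $t$ is matched, and by left-to-right order later pendants are paired only with in-pendants.
\end{enumerate}

\smallskip\noindent\emph{Counting.}
Again write $f=x_t$ and $g=x_{t-1}$. In arm $t$ of $F$, the anchors, the allowance of $\beta$ per pendant, and the surplus from in-pendants contribute at most $H+6N\beta+5d(N-f)$. What is left are the other matched spine nodes and the surplus from out-pendants. By (b), these come from the $3(N+f)$ symbols of $P_t^f$.

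A symbol none of whose $d$ spine nodes is matched contributes only its surplus, which is at most $d$. Any other symbol contributes at most $d$ plus its surplus. For such a symbol, (T1) and (a) show that the partner of its pendant, if it has one, comes from $Q_t^g$. These surpluses thus add up to the weight of an increasing matching between $P_t^f$ and $Q_t^g$. By Lemma~\ref{lem:select}, the total for arm $t$ is at most~\eqref{eq:arm}. Summing over $t$ gives $|M|\le C+\Psi$. \qed
\end{proof}

We finish with the classical view of a clique as a triangle of smaller cliques~\cite{NP}, which was applied to sequence problems in~\cite{ABV}. A fourth clique takes care of trees of different sizes.

\begin{theorem}\label{thm:clique}
Fix $\lambda\ge\gamma\ge1$. Suppose that the unit-cost edit distance between unlabeled rooted trees with at most $m^\gamma$ and at most $m$ nodes can be computed in $O(m^\lambda)$ time. Then, for infinitely many $\kappa$, a $\kappa$-clique in a $\nu$-vertex graph can be detected in time $O(\nu^{\lambda\kappa/(\gamma+2)+3\lambda})$. The reduction is combinatorial.
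\end{theorem}

\begin{proof}
Let $k\ge1$, $k'=\lfloor(\gamma-1)k\rfloor$ and $\kappa=3k+k'$. List the $k$-cliques $U_1,\dots,U_N$ and the $k'$-cliques, counting the empty set as a $0$-clique. If either list is empty, there is no $\kappa$-clique.

Take $d=\nu$, and let $q_{t,j}$ indicate the common neighbors of $U_j$. For each $k'$-clique $V$, let $p^V_{t,i}$ indicate the vertices of $U_i$ that are adjacent to all of $V$. Then $\ip{p^V_{t,i}}{q_{t,j}}\le k$, with equality exactly when every vertex of $U_i$ is adjacent to all of $V$ and all of $U_j$. So the resulting value $\Psi^V$ equals $3k$ exactly when $V$ extends to a $\kappa$-clique. Lemma~\ref{lem:tripod} gives trees $F^V$ and a single tree $G$, all of size $O(\nu^{k+2})$, with $\mu(F^V,G)=C+\Psi^V$.

Put a path of $|G|$ new nodes above each $F^V$ and above $G$. Let $F^*$ be a new root whose subtrees are the extended trees $F^V$, and let $G^*$ be a new root above the extended $G$. Consider a mapping between $F^*$ and $G^*$ that avoids the roots. If it matches no node of the path above $G$, its size is at most $|G|$. Otherwise all its nodes in $F^*$ are comparable with one node, so they lie in a single extended $F^V$. By the first part of Lemma~\ref{lem:shape},
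\[
\mu(F^*,G^*)=1+|G|+C+\max_V\Psi^V.
\]
Thus one distance computation decides whether there is a $\kappa$-clique.

We have $|G^*|=O(\nu^{k+2})$ and $|F^*|=O(\nu^{k+k'+2})$. So the sizes are at most $m$ and $m^\gamma$ for a suitable $m=\Theta(\nu^{k+2})$, and the construction takes $O(m^\gamma)$ time. The total time is $O(\nu^{\lambda(k+2)})$, and $k<(\kappa+1)/(\gamma+2)$ gives the stated bound. \qed
\end{proof}

Letting $\kappa$ grow, the Clique hypothesis forces $\lambda\ge(\gamma+2)\omega/3$, which is $\omega$ for trees of equal size. The combinatorial hypothesis forces $\lambda\ge\gamma+2$ for combinatorial algorithms. With $n=m^\gamma$, this is the bound $nm^2$ of Theorem~\ref{thm:alg}.

\section{Conclusions}\label{sec:conc}

Tree edit distance, rooted or unrooted, can be computed in $O(nm^2)$ time by a combinatorial algorithm. Under the combinatorial Clique hypothesis this is optimal up to subpolynomial factors for polynomially related sizes, even when the trees are rooted and carry no labels. The hardness of the problem therefore does not depend on large costs or large alphabets.

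With fast matrix multiplication, the exponent for unit costs lies between $\omega$ (under the Clique hypothesis) and $(3+\omega)/2$, and we have not determined it. By Theorem~\ref{thm:bd}, an improved exponent that extends to bounded integer costs and all pairs of subtrees would also improve the bounded-difference product. Conversely, by Theorems~\ref{thm:alg} and~\ref{thm:clique}, computing that product in $s^{\omega+o(1)}$ time would settle the question at $\omega$. Whether this is possible remains open.

\end{document}
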